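\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Lg}{\operatorname{Lg}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Full $p$-torsion over $F(\mu_p)$]{Full $p$-torsion of elliptic curves over cyclotomic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Merel and Stein studied the question of when an elliptic curve can have all of its $p$-torsion defined over $\Q(\mu_p)$. We consider this question with $\Q$ replaced by a totally real field $F$ of arbitrary degree, unramified at $p\geq 7$. We prove that if some elliptic curve over $F(\mu_p)$ has torsion subgroup of order divisible by $p^2$, then $p$ divides the relative class number of $F(\mu_p)$. The resulting bound on torsion does not depend on the degree of $F$, and we apply it to a field of infinite degree.
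\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $E$ an elliptic curve over a number field $K$. We say that $E$ has \textit{full $p$-torsion} over $K$ if $E[p]\subseteq E(K)$. The Weil pairing then forces $K$ to contain the group $\mu_p$ of $p$-th roots of unity, so the smallest conceivable field is $\Q(\mu_p)$. For $p\leq 5$ the modular curve $X(p)$ is rational and there are infinitely many examples over this field.

Merel \cite{mer2} studied larger $p$, using Kato's work on the Birch and Swinnerton-Dyer conjecture. By his results and those of Halberstadt, Merel and Stein \cite{ms} and Rebolledo \cite{reb}, there are no examples over $\Q(\mu_p)$ when $7\leq p<1000$. Their criteria are checked one prime at a time.

The same question can be asked over $F(\mu_p)$, for any totally real field $F$. Now examples exist for every $p$ if $F$ is suitably chosen (see Remark \ref{rem_exist}), and the problem is to say what is special about such an $F$. The uniform bounds of Merel \cite{mer1} and Parent \cite{par} show that its degree has to grow with $p$, but they say nothing about fields whose degree is large compared to $p$.

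In this note we show that such a field must be irregular at $p$. Write $\Cl$ for the $p$-part of the class group of $K=F(\mu_p)$, and $\Cl^{(n)}$ for the part of $\Cl$ on which $\Gal(K/F)$ acts by the $n$-th power of the Teichm\"uller character. The following is an analogue, for $X(p)$ and $X_1(p^2)$, of Kummer's theorem on the Fermat curve.

\begin{theorem}
\label{main_tm}
Let $p\geq 7$ be a prime, $F$ a totally real number field in which $p$ is unramified, and $K=F(\mu_p)$. Suppose that $p^2$ divides $\#E(K)_{tors}$ for some elliptic curve $E$ over $K$. Then $p$ divides the relative class number of $K$. More precisely, one of $\Cl^{(-1)}$, $\Cl^{(5)}$, $\Cl^{(7)}$ is nonzero, and if $p=7$ then $\Cl^{(-1)}\neq 0$.
\end{theorem}

For $F=\Q$ this contains the result of Merel and Stein for regular primes, with no upper limit on $p$. The main point, however, is that the degree of $F$ is unrestricted. The condition is only a necessary one, and we obtain no information when it is satisfied.

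Here is where the class group enters. Let $E$ have full $p$-torsion and let $v$ be a prime of $K$ above $p$. The reduction of $E$ at $v$ is either ordinary or multiplicative. In the ordinary case we form products of coordinates of torsion points which generate $p$-th powers of ideals, and compute their Kummer logarithmic derivatives at $v$. An identity in characteristic $p$ shows that the fifth and the seventh cannot both vanish.

In the multiplicative case we use the fact that $v$ is totally ramified over $F$, so that all the conjugates of a point of $X_0(p^2)(K)$ reducing to the cusp $\infty$ reduce to it as well. We then map their sum to a quotient of $J_0(p^2)$ which has rank $0$ over $F$. Arguments of this kind go back to Mazur \cite{maz} and Kamienny \cite{kam}; they are used at primes that do not split by Merel \cite{mer2} and by Najman \cite[Proposition 3.1]{naj}. Descent on $J_0(p^2)$ at Eisenstein primes above $p$ is due to Gross and Lubin \cite{gl} (see also \cite{gro} for $p=7$). We need a version of it over $F$, which we prove in full.

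Finally, in Theorem \ref{inf_tm} we give a field of infinite degree, containing $\mu_7$, over which no elliptic curve has a subgroup of rational points of order $49$.

\section{Elliptic curves with full $p$-torsion over $F(\mu_p)$}

From now on $p$, $F$ and $K$ are as in Theorem \ref{main_tm}. Every prime of $F$ above $p$ is totally ramified in $K$. Hence the mod $p$ cyclotomic character $\omega$ identifies $\Delta:=\Gal(K/F)$ with $\F_p^\times$. Let $\sigma_c\in\Delta$ correspond to $c$; then $\sigma_{-1}$ is the complex conjugation of the CM field $K$. So the $p$-part of the relative class number of $K$ is the product of the orders of the $\Cl^{(n)}$, with $n$ running over the odd classes modulo $p-1$.

For an $\F_p[\Delta]$-module $M$, we denote by $M^{(n)}$ its $\omega^n$-eigenspace, and by $\varepsilon_n=-\sum_c c^{-n}\sigma_c$ the projection onto it. If $v$ is a prime of $K$ above $p$ and $\pp$ is the maximal ideal of the ring of integers $\OO_v$ of $K_v$, then $p\OO_v=\pp^{p-1}$ and $\Delta$ acts on $\pp^i/\pp^{i+1}$ by $\omega^i$.

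\begin{lemma}
\label{lem_sing}
Let $n\not\equiv 1 \pmod{p-1}$ be odd, and suppose that $\Cl^{(n)}=0$. If $u\in K^\times$ has valuation divisible by $p$ at every prime not above $p$, then $\varepsilon_n u$ is trivial in $K^\times/K^{\times p}$.
\end{lemma}
\begin{proof}
Let $\beta$ represent $\varepsilon_nu$. The primes above $p$ are fixed by $\Delta$ and $\sum_c c^{-n}=0$, so all valuations of $\beta$ are divisible by $p$. Write $(\beta)=\mathfrak a^p$. The class of $\mathfrak a$ lies in $\Cl^{(n)}=0$, so we may take $\beta$ to be a unit. As $n$ is odd, $\beta^2$ and $\beta/\overline\beta$ agree modulo $p$-th powers, and $\beta/\overline\beta$ is a root of unity. But $\Delta$ acts on roots of unity modulo $p$-th powers by $\omega\neq\omega^n$. Hence $\beta$ is a $p$-th power.
\end{proof}

\begin{remark}
\label{rem_zeta}
Let $n$ be odd with $3\leq n\leq p-2$. By \cite[Theorem 3]{wil} and the congruences of Deligne and Ribet \cite{dr}, $\Cl^{(n)}\neq 0$ if and only if $p$ divides the numerator of $\zeta_F(n+1-p)$. So the conclusion of Theorem \ref{main_tm} says that $p$ divides one of $\zeta_F(-1)$, $\zeta_F(6-p)$, $\zeta_F(8-p)$ if $p\geq 11$, and that it divides $\zeta_F(-1)$ if $p=7$. We do not use this in the proof.
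\end{remark}

\begin{lemma}
\label{lem_red}
Let $E$ have full $p$-torsion over $K$. Then $E$ has good or split multiplicative reduction at every prime $w$ of $K$. If $w$ divides $p$ and the reduction is good, then it is ordinary.
\end{lemma}
\begin{proof}
If $j(E)$ is not integral at $w$, then $E/K_w$ is the twist of a Tate curve by a character of order at most $2$. This character occurs in $E[p]$, so it is trivial.

Otherwise let $L$ be the smallest extension of $K_w^{nr}$ over which $E$ has good reduction $\widetilde E$. The group $\Gal(L/K_w^{nr})$ acts faithfully on $\widetilde E$ by automorphisms, compatibly with reduction \cite[\S 2]{st}. If $w\nmid p$, or if $\widetilde E$ is ordinary, it fixes a point of order $p$ on $\widetilde E$. A nontrivial automorphism has at most $4$ fixed points, so $L=K_w^{nr}$.

It remains to exclude the case where $w$ divides $p$ and $\widetilde E$ is supersingular. Here the $p^2-1$ nonzero points of $E[p]$ lie in the formal group over $L$, and the valuations of their parameters add up to the valuation of $p$. So the absolute ramification index of $L$ is at least $p^2-1$. But it is at most $6(p-1)$.
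\end{proof}

Let $E:y^2=x^3+g_4x+g_6$ have full $p$-torsion over $K$ and let $P,Q$ be a basis of $E[p]$. For odd $n$ with $5\leq n\leq p-2$, put
\begin{equation}
\label{eq_u}
u_n=\prod_{a,b=1}^{p-1}y(aP+bQ)^{ab^{p-1-n}}\in K^\times.
\end{equation}
These are values of modular units; similar products of Siegel units appear in \cite{kl} and \cite{nak}.

\begin{lemma}
\label{lem_unit}
The valuation of $u_n$ at every prime $w\nmid p$ is divisible by $p$.
\end{lemma}
\begin{proof}
We claim that there is a nonzero linear form $l:E[p]\to\F_p$ such that $w(y(R))$, for $R\neq O$, depends only on $l(R)$. Up to a constant factor, $y$ is the function $\psi=2Y+a_1X+a_3$ on a minimal model at $w$. If the reduction is good, then $R$ reduces to a point of order $p$, so $\psi(R)$ is a unit and any $l$ will do. Otherwise $E/K_w$ is a Tate curve by Lemma \ref{lem_red}, with parameter $q=t^p$, and
$$\psi(z)=\sum_{k\in\Z}\frac{q^kz(1+q^kz)}{(1-q^kz)^3}.$$
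At $z=\zeta t^i\neq 1$, with $\zeta\in\mu_p$ and $0\leq i<p$, this has valuation $\min(i,p-i)w(t)$. This proves the claim.

The exponent $ab^{p-1-n}$ is a polynomial function on $E[p]$ which vanishes when $ab=0$. Its degree is less than $p-1$, so its sum over each of the lines $l=i$ is $0$ modulo $p$.
\end{proof}

To evaluate $u_n$ at a prime above $p$ we will use the following lemma. On a curve $y^2=x^3+g_4x+g_6$, let $D$ be the translation invariant derivation given by $Dx=2y$ and $Dy=3x^2+g_4$.

\begin{lemma}
\label{lem_charp}
Let $E:y^2=x^3+g_4x+g_6$ be an elliptic curve over an algebraically closed field of characteristic $p\geq 7$, let $P$ be a point of order $p$, and put
$$T_r=\sum_{a\in\F_p^\times}a\,(D^rx)(aP).$$
Then $T_3$ and $7T_5$ are not both zero.
\end{lemma}
\begin{proof}
Define rational functions on $E$ by
$$\Phi(R)=\sum_{a\in\F_p}x(R+aP),\qquad G(R)=\sum_{a\in\F_p^\times}a\,x(R+aP),\qquad W=\Phi\,DG-G\,D\Phi.$$
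They are regular outside $\langle P\rangle$. The function $\Phi$ is even and invariant under translation by $P$. It has degree $2$ on the \'etale quotient $E'=E/\langle P\rangle$. The function $G$ is odd, is regular at $O$ and satisfies $G(R+P)=G(R)-\Phi(R)$. Hence $W$ is also invariant under translation by $P$.

Let $z$ be the formal logarithm of $E$ in the parameter $-x/y$, truncated after degree $5$. It is an odd local parameter at $O$, with $Dz=1+O(z^6)$. Write
$$\Phi=z^{-2}+c_0+c_2z^2+O(z^4),\qquad G=h_1z+h_3z^3+h_5z^5+O(z^7).$$
Since $T_r=(D^rG)(O)$, we have $T_3=6h_3$ and $T_5=120h_5$. Multiplying out,
$$W=3h_1z^{-2}+(5h_3+c_0h_1)+(7h_5+3c_0h_3-c_2h_1)z^2+O(z^4).$$
So $W-3h_1\Phi$ has no poles and is constant. Suppose now that $T_3=7T_5=0$. Comparing coefficients gives
\begin{equation}
\label{eq_W}
W=h_1(3\Phi-2c_0),\qquad c_2h_1=0.
\end{equation}

If $h_1=0$, then $D(G/\Phi)=0$, so $G/\Phi$ is a $p$-th power. Its poles lie among the zeros of $\Phi$ and have order at most $2$, so it is constant. This is impossible, as translation by $P$ changes $G/\Phi$ by $-1$.

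Thus $h_1\neq 0$ and $c_2=0$. The function $X=\Phi-c_0$ is then $z^{-2}+O(z^4)$, so $(DX)^2-4X^3$ has no poles. Therefore
$$(DX)^2=4(X^3+\gamma),\qquad D^2X=6X^2$$
for a constant $\gamma$. We have $\gamma\neq 0$, since otherwise $DX/X$ would have degree $1$ on $E'$.

Now evaluate the first equation of \eqref{eq_W}, and its derivative $\Phi\,D^2G-G\,D^2\Phi=3h_1D\Phi$, at a zero of $\Phi$. There $G$ is regular and $X=-c_0$, and we obtain
$$G\,D\Phi=2h_1c_0,\qquad -6c_0^2\,G=3h_1D\Phi.$$
Multiplying the second equation by $D\Phi$ gives $-12h_1c_0^3=12h_1(\gamma-c_0^3)$. So $\gamma=0$, a contradiction.
\end{proof}

The last lemma provides the quotient of $J_0(p^2)$ that we will work with.

\begin{lemma}
\label{lem_form}
There exist a newform $f$ of weight $2$ on $\Gamma_0(p^2)$ and a prime $\lambda$ above $p$ of its coefficient field such that:
\begin{itemize}
\item[(a)] the semisimplification of the mod $\lambda$ Galois representation of $f$ is $\omega^2\oplus\omega^{-1}$;
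\item[(b)] the associated quotient $A_f$ of $J_0(p^2)$ has good reduction over every finite extension of $\Q_p$ with ramification index $p+1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, let $R$ be a maximal order, and let $U$ be the kernel of the map $\widehat R^\times\to R_p^\times\to\F_{p^2}^\times$. The set $S=H^\times\backslash\widehat H^\times/U$ classifies supersingular elliptic curves in characteristic $p$, with their canonical $\F_{p^2}$-structure, together with a nonzero $\F_{p^2}$-rational invariant differential. This description respects the action of $\F_{p^2}^\times$ and the Hecke correspondences at primes $\ell\neq p$; see \cite{ser}.

The Eisenstein series $E_4$ therefore defines a function $S\to\F_{p^2}$. It is nonzero, because the mass formula and the inequality $(p-1)/24>1/6$ give a supersingular curve with $j\neq 0$. It transforms under $\F_{p^2}^\times$ by the fourth power of a faithful character. Its Hecke eigenvalues are $\ell^s(1+\ell^3)$, where the integer $s$ depends only on the normalization of the Hecke operators.

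Let $\xi$ be the Teichm\"uller lift of the character by which $\F_{p^2}^\times$ acts. As this group has order prime to $p$, we can apply \cite[Lemme 6.11]{ds} to the $\xi$-eigenspace of functions on $S$. We obtain an automorphic representation of $H^\times$ whose Hecke eigenvalues lift those above. It is trivial at $\infty$ and unramified outside $p$, and its component at $p$ is trivial on the principal units and contains $\xi$. Since $p+1$ does not divide $4$, we have $\xi\neq\xi^p$, so this component is not a character. The Jacquet--Langlands correspondence \cite{jl} now gives a newform of weight $2$ and level $p^2$ which is supercuspidal of depth zero at $p$. Its nebentypus is an even character modulo $p$, hence a square. Twisting by a character modulo $p$, we get such a newform $f$ with trivial nebentypus.

By the theorems of Chebotarev and Brauer--Nesbitt, the semisimplified residual representation of $f$ is $\omega^{s'}\oplus\omega^{s'+3}$ for some $s'$. Its determinant is $\omega$, so $2(s'+1)\equiv 0\pmod{p-1}$. Twisting by the quadratic character modulo $p$ if necessary, we obtain (a).

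By \cite{car}, inertia at $p$ acts on the $\ell$-adic representations of $f$, for $\ell\neq p$, through $\chi\oplus\chi^p$ with $\chi$ a tame character. The determinant is unramified at $p$, so $\chi^{p+1}=1$. Now (b) follows from the criterion of N\'eron--Ogg--Shafarevich.
\end{proof}

\section{Proof of Theorem \ref{main_tm}}

Fix $f=\sum a_nq^n$ and $\lambda$ as in Lemma \ref{lem_form}. Let $A/\Q$ be an abelian variety isogenous to $A_f$ on which the whole ring of integers $\OO$ of the coefficient field acts.

\begin{proposition}
\label{prop_rank}
If $\Cl^{(-1)}=0$, then $A(F)$ is finite.
\end{proposition}
\begin{proof}
Let $\alpha\in\OO$ generate a positive power of $\lambda$. Since $A(F)$ is a finitely generated $\OO$-module and $\alpha$ is not a unit, it is enough to prove that $\alpha A(F)=A(F)$. By Lemma \ref{lem_form}(a), $\alpha$ is a composite of isogenies $\varphi:B\to B'$ over $\Q$, each with kernel $\F_p(i)$, where $i=2$ or $i=-1$. We show that every such $\varphi$ is surjective on $F$-points.

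A point $Y\in B'(F)$ lies in $\varphi B(F)$ if and only if its class in
$$H^1(F,\F_p(i))=H^1(K,\F_p(i))^\Delta\simeq(K^\times/K^{\times p})^{(1-i)}$$
is trivial. Let $\beta\in K^\times$ represent this class. As $B$ has good reduction outside $p$, the extension $K(\beta^{1/p})/K$ is unramified outside $p$.

\noindent\textsc{Case 1: $i=2$}\\
The valuations of $\beta$ away from $p$ are divisible by $p$, and $\beta=\varepsilon_{-1}\beta$ modulo $p$-th powers. So $\beta$ is a $p$-th power by Lemma \ref{lem_sing}.

\noindent\textsc{Case 2: $i=-1$}\\
It suffices to show that $\beta\in K_v^{\times p}$ for all $v$ above $p$. Indeed, the class of $Y$ is then unramified everywhere over $K$, so it is given by a $\Delta$-equivariant homomorphism $\Cl\to\F_p(-1)$, and this is zero by hypothesis.

Suppose that $\beta\notin K_v^{\times p}$. The graded pieces of the usual filtration of $K_v^\times/K_v^{\times p}$ are $\Z/p\Z$, on which $\Delta$ acts trivially, and quotients of $\pp^j/\pp^{j+1}$ for $1\leq j\leq p$. Only the piece with $j=2$ has character $\omega^2$. Hence, after multiplying $\beta$ by a $p$-th power in $K_v$, we have $v(\beta-1)=2$.

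Let $L=F_v(p^{1/(p+1)})$ and $M=K_vL$. The extension $M/K_v$ is tamely ramified; let $e$ be its ramification index. In $M$ the valuation of $\beta-1$ is $2e$, which is prime to $p$ and less than $pe$. So $M(\beta^{1/p})/M$ is totally ramified of degree $p$, with ramification break $pe-2e$. With the valuation normalized so that $p$ has valuation $1$, its discriminant has valuation
\begin{equation}
\label{eq_disc}
\frac{(p-1)(pe-2e+1)}{(p-1)e}>p-2.
\end{equation}

On the other hand, by Lemma \ref{lem_form}(b), $\varphi$ extends to an isogeny of abelian schemes over $\OO_L$. By \cite{ot}, its kernel is $\mathcal G=\Spec\OO_L[X]/(X^p-aX)$ for some $a$ with $0\leq v_L(a)\leq p+1$, and inertia acts on its points by $\theta^{v_L(a)}$. Here $\theta$ is the fundamental tame character of order $p-1$ of the inertia group of $L$. On this group $\omega=\theta^{p+1}=\theta^2$, so $v_L(a)\equiv-2\pmod{p-1}$. As $p\geq7$, this forces $v_L(a)=p-3$.

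The point $Y$ extends to a section over $\OO_M$, and its inverse image under $\varphi$ is a $\mathcal G$-torsor. This torsor is the spectrum of an order in $M(\beta^{1/p})$, and it has the same discriminant as $\mathcal G$, namely $(a^p)$. The normalized valuation of $a^p$ is $p(p-3)/(p+1)<p-2$, which contradicts \eqref{eq_disc}.
\end{proof}

We have no control over $A(K)$. The next proof gets around this by taking traces of $p$ different points.

\begin{proposition}
\label{prop_mult}
Let $E$ have full $p$-torsion over $K$ and let $v$ be a prime above $p$. If $\Cl^{(-1)}=0$, then $E$ does not have split multiplicative reduction at $v$.
\end{proposition}
\begin{proof}
Let $\kappa:X_0(p^2)\to J_0(p^2)\to A$ be the natural map over $\Q$ with $\kappa(\infty)=0$. Embed the coefficient field of $f$ in $\overline K_v$, and let $\eta$ be the invariant differential on $A$ over $\overline K_v$ with $\kappa^*\eta=f\,dq/q$. Integrating $\eta$ gives a homomorphism $\log_\eta:A(K_v)\to\overline K_v$.

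For nonzero $s\in\pp$, let $x(s)\in X_0(p^2)(K_v)$ be the point $(\mathbb G_m/s^\Z,\mu_{p^2})$. The standard model of $X_0(p^2)$ over $\Z_p$ is smooth along $\infty$, with completion $\Z_p[[q]]$ given by the Tate curve \cite{km}. By the N\'eron mapping property, $\kappa$ sends this completion to the formal group of the N\'eron model of $A$. Hence
\begin{equation}
\label{eq_log}
\log_\eta\kappa(x(s))=\sum_{n\geq1}\frac{a_n}{n}s^n.
\end{equation}

Suppose that $E/K_v$ is a Tate curve. Its parameter is $t^p$ for some nonzero $t\in\pp$, because $E[p]$ is rational. The subgroups of order $p$ of $E$ are $C=\mu_p$ and $C_\zeta=\langle\zeta t\rangle$ for $\zeta\in\mu_p$, and all of them are defined over $K$. Compose the dual of $E\to E/C_\zeta$ with $E\to E/C$. The result is the map $z\mapsto z^{p^2}$ on $\mathbb G_m/(\zeta t)^\Z$, which has kernel $\mu_{p^2}$. Thus $x(\zeta t)\in X_0(p^2)(K)$ for every $\zeta\in\mu_p$.

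Since $\Delta=\Gal(K_v/F_v)$, we have $\sigma_c(x(\zeta t))=x(\zeta^c\sigma_c(t))$. The point $\sum_c\kappa(\sigma_c(x(\zeta t)))$ lies in $A(F)$, so it is torsion by Proposition \ref{prop_rank}. By \eqref{eq_log},
$$\sum_{c\in\F_p^\times}\sum_{n\geq1}\frac{a_n}{n}\,\zeta^{cn}\sigma_c(t)^n=0\qquad\text{for all }\zeta\in\mu_p.$$
Multiply by $\zeta^{-1}$ and sum over $\zeta$. Only the terms with $cn\equiv1\pmod p$ survive, and after dividing by $p$ we get
$$\sum_{p\nmid n}\frac{a_n}{n}\,\sigma_{1/n}(t)^n=0.$$
The first term is $t$, and all the others have valuation at least $2v(t)$. This is a contradiction.
\end{proof}

\begin{proposition}
\label{prop_ord}
Let $E$ have full $p$-torsion over $K$ and let $v$ be a prime above $p$. Suppose that $\Cl^{(5)}=0$ and, if $p>7$, that $\Cl^{(7)}=0$. Then $E$ does not have good ordinary reduction at $v$.
\end{proposition}
\begin{proof}
Suppose that it does. Choose a model $y^2=x^3+g_4x+g_6$ over $K$ with good reduction $\widetilde E$ at $v$, and a basis $P,Q$ of $E[p]$ with $Q$ in the formal group. The reduction $\widetilde P$ has order $p$, so all the factors in \eqref{eq_u} are units at $v$.

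The truncated logarithm $\Lg(1+s)=\sum_{i=1}^{p-1}(-1)^{i-1}s^i/i$ defines a $\Delta$-equivariant homomorphism from $1+\pp$ to the $\F_p$-vector space $\pp/\pp^p$. We extend it to $\OO_v^\times$ by making it trivial on the roots of unity of order prime to $p$.

Let $t=-x/y$ be the parameter of the formal group and let $z(t)\in\OO_v[t]$ be its logarithm, truncated after degree $p-1$. The valuations of the $p-1$ elements $t(bQ)$ add up to $v(p)=p-1$, so $\pi=z(t(Q))$ is a uniformizer. Since $z$ is additive modulo terms of degree $p$, we have $z(t(bQ))\equiv b\pi\pmod{\pp^p}$.

Put $L_i=D^{i-1}(Dy/y)$. For $a\neq0$ and $R$ in the formal group, $y(aP+R)/y(aP)$ is a power series in $t=t(R)$ with coefficients in $\OO_v$ and constant term $1$. By Taylor's formula its logarithm is $\sum_{i=1}^{p-1}L_i(aP)z^i/i!$ modulo $t^p$. The truncated series all have integral coefficients, so in $\pp/\pp^p$ we have
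$$\Lg y(aP+bQ)=\Lg y(aP)+\sum_{i=1}^{p-1}L_i(aP)\frac{b^i\pi^i}{i!}.$$
Let $n=5$, or let $n=7$ and $p>7$. For $0\leq i\leq p-1$, the sum $\sum_{b\in\F_p^\times}b^{i-n}$ is $-1$ if $i=n$ and is $0$ otherwise. Hence
$$\Lg u_n=-\frac{\pi^n}{n!}\sum_{a=1}^{p-1}a\,L_n(aP).$$
By Lemmas \ref{lem_unit} and \ref{lem_sing}, $\varepsilon_n\Lg u_n=0$. As $\varepsilon_n$ is the identity on $\pp^n/\pp^{n+1}$, we conclude that
\begin{equation}
\label{eq_kum}
\sum_{a\in\F_p^\times}a\,L_n(a\widetilde P)=0.
\end{equation}

The duplication formula gives
$$L_2=12x-\frac{(3x^2+g_4)^2}{y^2}=4(x-x\circ[2]),$$
and so $L_n=4\left(D^{n-2}x-2^{n-2}(D^{n-2}x)\circ[2]\right)$. The left hand side of \eqref{eq_kum} is therefore $4(1-2^{n-3})T_{n-2}$, where $T_r$ is attached to $(\widetilde E,\widetilde P)$ as in Lemma \ref{lem_charp}. Thus $12T_3=0$, and $60T_5=0$ if $p>7$. In all cases $T_3=7T_5=0$, contradicting Lemma \ref{lem_charp}.
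\end{proof}

Now let $p^2$ divide $\#E(K)_{tors}$. Either $E$ has full $p$-torsion over $K$, or $E(K)$ has a point $R$ of order $p^2$. In the second case $E/\langle pR\rangle$ has full $p$-torsion over $K$, generated by the image of $R$ and by $E[p]/\langle pR\rangle\simeq\mu_p$. So we may assume that $E$ has full $p$-torsion. By Lemma \ref{lem_red}, its reduction at a prime above $p$ is split multiplicative or good ordinary. Theorem \ref{main_tm} follows from Propositions \ref{prop_mult} and \ref{prop_ord}, noting that $\Cl^{(5)}=\Cl^{(-1)}$ when $p=7$.

\section{Torsion of order $49$ over a field of infinite degree}

As Theorem \ref{main_tm} does not involve the degree of $F$, it can be applied to all the layers of an infinite tower at once. We do this for $p=7$ and the cyclotomic $\Z_3$-extension of $\Q$. Recall that over $\Q(\mu_7)$ the curve $X(7)$ is the Klein quartic
\begin{equation}
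\label{eq_klein}
x^3y+y^3z+z^3x=0,
\end{equation}
and that its $24$ cusps are defined over $\Q(\mu_7)$; see \cite{elk}.

\begin{theorem}
\label{inf_tm}
Let $K_\infty=\Q(\mu_{3^\infty})^+(\mu_7)$. For every elliptic curve $E$ over $K_\infty$, the $7$-primary torsion of $E(K_\infty)$ has order at most $7$. In particular, the only $K_\infty$-points of \eqref{eq_klein} are the cusps.
\end{theorem}
\begin{proof}
By Theorem \ref{main_tm}, it is enough to show that $\Cl^{(-1)}=0$ for $p=7$ and $F=\Q(\mu_{3^m})^+$, for every $m$. Here $K/\Q$ is abelian of degree prime to $7$. After extending scalars, $\Cl^{(-1)}$ is the sum of its $(\chi\omega)^{-1}$-components, where $\chi$ runs over the even characters modulo $3^m$. Such a component vanishes if $B_{1,\chi\omega}$ is a $7$-adic unit \cite[Theorem 2]{mw}, and $B_{1,\chi\omega}\equiv B_{2,\chi}/2$ by \cite[Corollary 5.13]{was}. So we have to show that each $B_{2,\chi}$ is a $7$-adic unit.

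If $\chi$ is trivial, then $B_{2,\chi}=1/6$. If $\chi$ has conductor $9$ and $\chi(2)=\rho$, then
$$9B_{2,\chi}=\sum_{b=1}^8\chi(b)b^2=65+53\rho+41\rho^2=12(2+\rho),$$
and $2+\rho$ has norm $3$.

For conductor $3^k$ with $k\geq3$ we take traces, as in Washington's work on class numbers in towers \cite[Chapter 16]{was}. Suppose that $\sum_{0<b<3^k}\chi(b)B_2(b/3^k)$ vanishes in $\F_7(\chi)$, where $B_2(X)=X^2-X+1/6$. The trace to $\F_7$ of a root of unity of $3$-power order is zero unless it lies in $\mu_3$. Also, $\chi(b/a)\in\mu_3$ if and only if $b\equiv\pm a\pmod{3^{k-1}}$. Take $a=1$ or $a=4$, multiply the sum by $\chi(a)^{-1}$ and take the trace. Using $B_2(1-X)=B_2(X)$, we get
$$\sum_{j=0}^2\rho^jB_2\left(\frac a{3^k}+\frac j3\right)=0\quad\text{in }\F_7,$$
where $\rho=\chi(1+3^{k-1})$ is a primitive cube root of unity. The left hand side equals $2a/(3^k(\rho-1))$ plus a term independent of $a$. It cannot vanish for both $a=1$ and $a=4$.
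\end{proof}

\begin{remark}
The hypothesis that $p$ is unramified in $F$ cannot be removed from Theorem \ref{main_tm}. If $\rho$ is a primitive cube root of unity, then $(1:\rho:\rho^2)$ is a non-cuspidal point of \eqref{eq_klein}. So there is an elliptic curve with full $7$-torsion over $\Q(\sqrt{21})(\mu_7)=\Q(\mu_{21})$, a field of class number $1$. The same point shows that Theorem \ref{inf_tm} fails over the quadratic extension $K_\infty(\rho)$.
\end{remark}

\begin{remark}
\label{rem_exist}
For every $p\geq7$ there exist $F$ and $E$ as in Theorem \ref{main_tm}. The curve over $\Q$ classifying elliptic curves with a symplectic isomorphism $E[p]\simeq\Z/p\Z\times\mu_p$ is smooth and geometrically connected. It has real points, and the Tate curve with parameter $p^p$ gives a $\Q_p$-point. By \cite[Th\'eor\`eme 1.3]{mb}, it has a point over a totally real field in which $p$ splits completely.

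For $p=7$ one can be explicit. Let $m\geq2$ be an integer with $m\not\equiv0,5\pmod7$, and let $F=\Q(u)$, where $u^3-m^3u-m=0$. This cubic is irreducible, and its discriminant $m^2(4m^7-27)$ is positive and prime to $7$. The point $(1:-m:u)$ lies on \eqref{eq_klein} and is not defined over $\Q(\mu_7)$. So $7$ divides the relative class number of $F(\mu_7)$ and, by Remark \ref{rem_zeta}, the numerator of $\zeta_F(-1)$, for every such $m$.
\end{remark}

\end{document}
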